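\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Noncommutative crepant resolutions of nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Exam}[Thm]{Example}
\def\C{{\mathbf C}}
\def\Z{{\mathbf Z}}
\def\0{{\mathcal O}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\A{{\mathcal A}}
\def\D{{\mathcal D}}
\def\HC{{\mathcal H}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\maketitle

\section{Introduction}

Let $G$ be a complex semisimple group of adjoint type with Lie algebra
$\g$, and let $\0\subset\g$ be a nilpotent orbit. We write $Y=\Spec R$
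for the normalization of $\bar\0$. The crepant resolutions of this
symplectic singularity are well understood. By a theorem of Fu \cite{Fu},
each projective one is a Springer map $T^*(G/P)\to Y$. For classical $\g$,
the work of Spaltenstein \cite{Sp} and Hesselink \cite{He} tells from the
Jordan type whether such a resolution exists, and Namikawa \cite{Na1}
joined any two of them by Mukai flops.

Many orbits have no crepant resolution. Van den Bergh \cite{V1} introduced
a substitute: a {\em noncommutative crepant resolution} (NCCR) of a normal
Gorenstein domain $R$ is an algebra $\End_R(M)$, with $M\ne0$ finitely
generated and reflexive, which is Cohen--Macaulay over $R$ and has finite
global dimension. A Springer resolution gives an NCCR by Kaledin \cite{Ka};
see Hara \cite{Ha} for the minimal orbit of type A. Related constructions
for cones and for quotient singularities are due to Kuznetsov \cite{Ku} and
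to \v{S}penko and Van den Bergh \cite{SV}. Fewer methods are available for
showing that no NCCR exists (cf.\ \cite{Da}). In this paper we decide the
existence question for every nilpotent orbit.

Recall that $\0$ is {\em birationally induced} from a nilpotent orbit
$\0_L$ of a Levi subgroup $L\subset P$ if the generalized Springer map
$G\times^P(\bar\0_L\times\mathfrak n(P))\to\bar\0$ is birational. It is
{\em birationally rigid} if this happens only for $L=G$. Every orbit is
birationally induced from a birationally rigid $\0_L$, and $(L,\0_L)$ is
unique up to conjugacy. The ring $\C[\0_L]$ has a unique filtered
quantization, whose infinitesimal character we denote by $\gamma(\0_L)$.
In these terms, $Y$ has a projective crepant resolution exactly when
$\0_L=\{0\}$. Our main result is the noncommutative counterpart of this
statement.
\vspace{0.12cm}

{\bf Theorem 6.2}. {\em The following conditions are equivalent.

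(i) $Y$ has a noncommutative crepant resolution.

(ii) $\gamma(\0_L)$ is a regular infinitesimal character of $L$.

(iii) The component of $\0_L$ in each simple factor of $\mathrm{Lie}(L)$
is zero or is one of the following orbits, where $a\ge1$ and $b\ge0$.}
$$
\begin{array}{ll}
\mathfrak{sp}: & [2,1^{2a}]\\
\mathfrak{so}: & [2^{2a},1^{2b+1}],\ [3,2^{2a},1^{2b+1}]\\
G_2: & A_1,\ \tilde A_1\\
F_4: & A_1,\ A_2+\tilde A_1,\ \tilde A_2+A_1\\
E_6: & 3A_1,\ 2A_2+A_1\\
E_7: & (3A_1)',\ 4A_1,\ 2A_2+A_1\\
E_8: & 3A_1,\ 4A_1,\ 2A_2+A_1,\ 2A_2+2A_1,\ 2A_3,\ A_4+A_3,\ A_5+A_1
\end{array}
$$

No grading, equivariance or other hypothesis is imposed on the NCCR in
(i). For classical $\g$ the theorem gives a simple rule in terms of the
Jordan type (Corollary 6.3). Three examples are given at the end of the
paper. We do not address whether different NCCRs of $Y$ are derived
equivalent.

The harder implication is (i) $\Rightarrow$ (ii). A Poisson deformation
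reduces it to a birationally rigid orbit. There an arbitrary NCCR can be
quantized to a Calabi--Yau algebra $\A$ with $\HH^2(\A)=0$, and an integral
Weyl group acts on a Grothendieck group $V$ of equivariant $\A$-modules.
In \S3 we prove two facts about $V$. If some wall-crossing functor is
non-zero, then $V$ contains the sign representation and a sign twist of a
reflection representation. Moreover, $V$ is induced from a character of a
subgroup. When $\gamma(\0)$ is singular, these facts together contradict
$\HH^2(\A)=0$ (\S4). For the other implication (\S5) we use reduction
modulo $p$, following the idea of Bezrukavnikov and Kaledin \cite{BK},
\cite{Ka} and using a theorem of Bezrukavnikov and Mirkovi\'c \cite{BM}.
The characters $\gamma(\0_L)$ were computed by Losev, Mason-Brown and
Matvieievskyi \cite{LMM}, \cite{MM}, and the list in (iii) rests on their
results.
\vspace{0.15cm}

{\bf Notation and Convention}. We put $\dim\0=2n$ and $\dim G/B=N$. We fix
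a Cartan subalgebra $\h$ with Weyl group $W$. We put $S=\mathrm{Sym}(\h)$
and denote by $H=\bigoplus H^j$ the coinvariant algebra $S/(S^W_+)$.
For an algebra $A$, put $A^e=A\otimes A^{op}$ and
$A^!=\RHom_{A^e}(A,A^e)$. We call $A$ {\em smooth} if it is a perfect
$A^e$-module, and {\em Calabi--Yau of dimension $d$} if moreover
$A^!\cong A[-d]$. In that case $\HH_i(A,X)\cong\HH^{d-i}(A,X)$ for every
complex of bimodules $X$ \cite{V2}. Tensor products of complexes are
derived. Constituents of a lattice with a group action are those of its
complexification.

\section{Nilpotent orbits and reflexive modules}

The ring $R=\C[\0]$ is normal and Gorenstein with trivial canonical
module. It is graded so that linear functions have degree one. It is
defined over $\mathbf Q$, so $R_k$ makes sense for a field $k$ of
characteristic zero or of large characteristic. We denote by $\hat R_k$
its completion at the vertex.

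Let $Y^\circ\subset Y$ be the union of the $G$-orbits of codimension at
most $2$. Its complement has codimension at least $4$, and its
singularities are transversally Kleinian. Thus $Y^\circ$ is the coarse
space of a smooth orbifold, isomorphic to it over the smooth locus. Let
$\pi:X^\circ\to Y^\circ$ be the minimal resolution. We call a reflexive
module {\em admissible} if the corresponding reflexive sheaf on the
orbifold is locally free.

The following facts can be found in \cite{Lo}, \cite{LMM} and \cite{MM}.

\begin{Prop}
Let $(L,\0_L)$ be as in the Introduction. Put $Y_L=\Spec\C[\0_L]$, and let
$\mathfrak z$ be the center of $\mathrm{Lie}(L)$.

(i) For general $z\in\mathfrak z$, the family
$\mathcal X=G\times^P(\C z\times Y_L\times\mathfrak n(P))\to\Spec\C[t]$
has a central fiber containing $X^\circ$, and is smooth along $X^\circ$.
The graded ring $\tilde R=\C[\mathcal X]$ is flat over $\C[t]$, with
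$\tilde R/t=R$ and $\Spec\tilde R[t^{-1}]=(G\times^LY_L)\times\C^*$.

(ii) For $\lambda\in\mathfrak z^*$ there is a $G$-equivariant filtered
quantization $A_\lambda$ of $R$, with a quantum moment map
$U(\g)\to A_\lambda$ of infinitesimal character $\gamma(\0_L)+\lambda$.
The weight $\gamma(\0_L)$ is rational.

(iii) If $\0$ is birationally rigid, then $Y^\circ$ is smooth and
$H^i(Y^\circ,\C)=0$ for $i=1,2$.
\end{Prop}

\begin{Lem}
Assume that $\hat R_k$ has an NCCR for some field $k$ of characteristic
zero. Then $R$ has an NCCR $\End_R(M)$ with $M$ graded, $G$-equivariant
and admissible.
\end{Lem}

{\em Proof}. We may assume that $k$ is algebraically closed. Let
$\Lambda=\End(M)$ be the given NCCR. On the orbifold, $M$ is locally free
outside a closed set of codimension at least $3$. As $\Lambda$ is
Cohen--Macaulay, it has no $H^1$ on the complement of this set. The
obstruction to lifting a vector field to $M$ lies in this group. Hence the
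Euler field and the vector fields of $\g$ lift to $M$.

We now argue as in \cite{KMV}. A lift of the Euler field acts on the finite
dimensional spaces $M/\mathfrak m^jM$, and its semisimple part is again a
lift. The sum of its eigenspaces is a finitely generated $R_k$-module with
completion $M$. Shifting the eigenvalues in each coset of $\Z$, we get a
grading. This graded module gives an NCCR of $R_k$. It is defined over a
finitely generated field, so we may take $k=\C$.

The pairs consisting of $g\in G$ and a graded isomorphism $g^*M\cong M$
form a linear algebraic group. It maps onto $G$ because $\g$ lifts. By
Levi's theorem, the universal cover of $G$ acts on $M$. We decompose $M$
under the center of this cover, and tensor each summand with a finite
dimensional representation of the opposite central character. This does
not change the Morita class of $\Lambda$, and $G$ now acts. The non-free
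locus in the orbifold is $G$-stable and of codimension at least $3$, hence
empty. \hfill Q.E.D.

\begin{Lem}
Let $D$ be a complete discrete valuation ring with uniformizer $t$ and
with algebraically closed residue field $k$ of zero or large
characteristic. Let $R'$ be a flat $D$-algebra of finite type with
$R'/t=R_k$. Assume that $X^\circ_k$ extends to a smooth $D$-scheme over
$\Spec R'$. If $\hat R_k$ has an NCCR $\Lambda=\End(M)$ with $M$
admissible, then the completion $\hat R'$ at the vertex has an NCCR.
\end{Lem}

{\em Proof}. We base change all schemes to $\hat R'$, which is normal and
Gorenstein. \'Etale locally on $Y^\circ$, $M$ is a sum of the modules of
the McKay correspondence. Hence $\mathcal M=\pi^*M/\mathrm{torsion}$ is a
vector bundle with $R\pi_*\mathcal M=M$ and
$R\pi_*\mathcal End(\mathcal M)=\Lambda$ (cf.\ \cite{AV}, \cite{V3}). By
depth, $H^i(X^\circ,\mathcal End(\mathcal M))=0$ for $i=1,2$. So
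$\mathcal M$ extends to a compatible system of bundles $\mathcal M_m$
modulo $t^m$, and $\Lambda'=\varprojlim\End(\mathcal M_m)$ is a finite
$\hat R'$-algebra without $t$-torsion such that $\Lambda'/t=\Lambda$.
It follows that $\Lambda'$ is Cohen--Macaulay, has finite global
dimension, and is Azumaya in codimension one.

Put $M'=\varprojlim\Gamma(\mathcal M_m)$; then $M'/t\subset M$. The module
$H^1(X^\circ,\mathcal M)=H^1(Y^\circ,M)$ is torsion, and is finitely
generated by Grothendieck's finiteness theorem. The images of the
obstruction maps $\Gamma(\mathcal M_m)\to H^1(X^\circ,\mathcal M)$
increase with $m$, so they are constant for $m\ge m_0$. A section of
$\mathcal M_m$ therefore extends one step further after a correction
divisible by $t^{m-m_0}$. Hence $M'/t$ is the image of
$\Gamma(\mathcal M_{m_0+1})$, which has torsion cokernel in $M$. Thus $M'$
has the same rank as $M$. The map $\Lambda'\to\End(M'^{\vee\vee})$ is then
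an isomorphism in codimension one, hence everywhere. \hfill Q.E.D.

\section{Harish-Chandra bimodules}

Fix a regular dominant $\gamma\in\h^*$. Its integral Weyl group $W_\gamma$
consists of the $w$ such that $w\gamma-\gamma$ is in the root lattice. The
letter $s$ will denote a simple reflection of $W_\gamma$. Let $U=U(\g)$,
let $Z$ be its center, and let $U_\gamma$ be the central quotient at
$\gamma$.

By a {\em Harish-Chandra algebra} we mean an algebra $\A$ with a
$G$-action, a quantum moment map $U\to\A$, and a compatible filtration
bounded below, such that $\gr\A$ is a finite $\mathrm{Sym}(\g)$-algebra
supported on the nilpotent cone. A finitely generated $G$-equivariant
$\A$-module is an $(\A,U)$-bimodule, of finite length as a Harish-Chandra
$(U,U)$-bimodule. Let $\HC(\A)$ be the category of such modules with
generalized infinitesimal character $\gamma$ on the right. Its projectives
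are summands of modules $\A\otimes F$, with $F$ a finite dimensional
$G$-module. It is the module category of a finite dimensional algebra,
which has finite global dimension when $\A$ does. We put
$$V=V(\A):=K_0(\HC(\A)).$$

Since $\gamma$ is regular, the completion of $Z$ at $\gamma$ is $\hat S$.
So each $z\in\h$ gives a nilpotent natural endomorphism of the objects of
$\HC(\A)$. The projective functors $\theta_w$ $(w\in W_\gamma)$ of
\cite{BG} act through the right $U$-structure. They make $V$ a right
$W_\gamma$-module, on which $\theta_w$ acts as the Kazhdan--Lusztig element
$c_w$ at $q=1$; in particular $c_s=1+s$. The category $\HC(U_\gamma)$ is a
regular block of category $\mathcal O$, and $V(U_\gamma)=\Z[W_\gamma]$.
Here $w$ is the class of a Verma object $\Delta_w$, and $\Delta_1=U_\gamma$.

For an irreducible representation $E$ of $W_\gamma$, put
$E^\dagger=E\otimes\sgn$. Let $b(E)$ be the lowest degree in which $E$
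occurs in $S$, and let $a(E)$, $a(w)$ be Lusztig's invariants \cite{Lu}.
We have $a(E)\le b(E)$, and $E$ is called {\em special} if equality holds.
The span $J_a$ of the $c_w$ with $a(w)\ge a$ is the sum of the blocks of
$\C[W_\gamma]$ with $a(E^\dagger)\ge a$. We call a special $E$
{\em exceptional} if $E^\dagger$ is not special. This happens only when
$E$ has as a tensor factor the representation $\phi_{512,11}$ of $E_7$, or
$\phi_{4096,11}$ or $\phi_{4096,26}$ of $E_8$; the second index is $b$.
For $X\ne0$ in $\HC(\A)$, put $a(X)=\max\{a(w);\ \theta_wX\ne0\}$.

\begin{Prop}
Let $X\ne0$ have Gelfand--Kirillov dimension $2d$. The $W_\gamma$-module
generated by $[X]$ contains a special $E$ with $b(E)=N-d$. It also
contains a special $E$ with $a(E^\dagger)=a(X)$.
\end{Prop}

{\em Proof}. This is a consequence of the theory of Goldie rank
polynomials (\cite{Jo}, \cite{BV}). Regard $X$ as a $(U,U)$-bimodule and
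choose a composition factor of maximal dimension (resp.\ maximal $a$).
Project $[X]$ to the subquotient belonging to the two-sided cell of this
factor. The Goldie rank polynomials, suitably scaled, map that subquotient
equivariantly onto the special representation of the cell, and each simple
object goes to a polynomial which is positive at $\gamma$. So $[X]$ has
non-zero image. \hfill Q.E.D.
\vspace{0.12cm}

Assume that $\A$ has finite global dimension. Then the Euler form $\chi$
on $V$ is unimodular. A simple object $K$ is an $(\A,U_\gamma)$-bimodule,
so it gives a functor
$$F_K=\RHom_\A(K,-):D^b(\HC(\A))\to D^b(\HC(U_\gamma)),$$
which commutes with the $\theta_w$ and with the action of $\h$. The
coefficient of $1$ in $[F_KX]\in\Z[W_\gamma]$ is $\chi(K,X)$. Hence
\begin{equation}
(F_K)_K:V\to\bigoplus\nolimits_K\Z[W_\gamma]\quad\mbox{is injective.}
\end{equation}

\begin{Prop}
Assume that $\A$ has finite global dimension, that some $\theta_s$ is
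non-zero on $\HC(\A)$, and that $V$ has no exceptional constituent. Then
$V$ contains $\sgn$, and it contains some $E$ such that $E^\dagger$ is a
non-trivial constituent of $\h$.
\end{Prop}

{\em Proof}. Let $a$ be the least positive value of $a(X)$ on simple
objects $X$. We first construct a trace, that is, a linear function on
endomorphisms which takes the same value on $\varphi\psi$ and
$\psi\varphi$.

Let $\mathcal S_a$ be the additive category generated by the projectives
$\theta_wU_\gamma$ with $a(w)\ge a$. By Soergel (\cite{So1}, \cite{So2}),
projectives of $\HC(U_\gamma)$ correspond to Soergel bimodules $B$ over
$S$, and morphisms to elements of $\C\otimes_S\Hom(B,B')$. The action of
$\h$ is the right action, and $\theta_s$ is $-\otimes_{S^s}S$. Over the
fraction field of $S$, we have $B=\bigoplus_{y\in W_\gamma}B_y$, where $z$
acts on the right of $B_y$ as $y(z)$ acts on the left. For
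$\varphi\in\End(B)$, put
$$\mathrm{ch}(\varphi)=\sum_y y\otimes\mathrm{tr}(\varphi|B_y)
\in\C[W_\gamma]\otimes S.$$
A degree zero endomorphism of an indecomposable bimodule is a scalar plus
a nilpotent. So, for objects of $\mathcal S_a$, the constant term of
$\mathrm{ch}(\varphi)$ lies in $J_a$. Therefore its linear term
$$\tau(\varphi)\in(\C[W_\gamma]/J_a)\otimes\h$$
depends only on $\varphi$ modulo $S_+$. It is a trace on $\mathcal S_a$,
and it extends to the homotopy category $K^b(\mathcal S_a)$ by alternating
sums. For an object of class $\sum m_yy$ in this category, we have
\begin{equation}
\tau(\theta_s\varphi)=\tau(\varphi)(1+s),\qquad
\tau(z)=\sum_y m_y\,y\otimes y(z).
\end{equation}

Let $\mathcal P$ be the additive category generated by the projective
covers of the simple objects $X$ with $a(X)>0$. For such $X$, choose $w$
with $a(w)\ge a$ and $\theta_wX\ne0$. By adjunction, the cover of $X$ is a
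summand of $\theta_{w^{-1}}Q$ for some projective $Q$. Hence
$F_K(\mathcal P)\subset K^b(\mathcal S_a)$. By adjunction again,
$\theta_sQ\in\mathcal P$ for every projective $Q$. So
$\varphi\mapsto\tau(F_K\theta_s\varphi)$ is a trace on all projectives of
$\HC(\A)$. By Lenzing's theorem \cite{Le}, a trace on the projectives of a
finite dimensional algebra of finite global dimension vanishes on
nilpotent endomorphisms. With (2), this gives
\begin{equation}
\tau(z|F_KQ)(1+s)=0\qquad(Q\in\mathcal P,\ z\in\h).
\end{equation}

Let $V'=K_0(\mathcal P)$. Each $1+s$ kills $V/V'$, so $V'$ contains all
constituents of $V$ other than $\sgn$. By (2), the maps
$[Q]\otimes z\mapsto\tau(z|F_KQ)$ are equivariant, for the diagonal action
on $V'\otimes\h$ and the action on the first factor of the target. The map
$y\otimes z\mapsto y\otimes y(z)$ is an automorphism of
$\C[W_\gamma]\otimes\h$. Hence, by (1), our maps are jointly injective on
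the components $E_1$ of $V'\otimes\h$ with $a(E_1^\dagger)<a$. By (3),
every such $E_1$ is $\sgn$.

By Proposition 3.1, $V'$ contains a special $E$ with $a(E^\dagger)=a$. As
$E$ is not exceptional, $E^\dagger$ occurs in $S^a$. So
$E^\dagger\otimes\h$ has a constituent in common with $S^{a-1}$, and
$E\otimes\h$ does contain such an $E_1$. Thus $\sgn\subset E\otimes\h$,
which means $E^\dagger\subset\h$. Since $a>0$, $E^\dagger$ is not trivial.

Finally, suppose that no simple object has $a(X)=0$. Then $\mathcal P$
contains all projectives, and Lenzing's theorem applies to $\tau\circ F_K$
itself. So there is no $E_1$ as above, a contradiction. A simple object
with $a(X)=0$ is killed by every $\theta_s$, so it spans a copy of $\sgn$.
\hfill Q.E.D.
\vspace{0.12cm}

Let $\D(\A)$ be the equivariant derived category of Harish-Chandra
$(\A,U_\gamma)$-bimodules, in the sense of Bernstein and Lunts \cite{BL}.
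Its objects are complexes of equivariant $\A$-modules, with total
cohomology of finite length, on which the Koszul resolution of the
character $\gamma$ of $Z$ acts. They are the kernels of functors
$D(U_\gamma)\to D(\A)$ commuting with the strong actions of $G$. We have
$K_0(\D(\A))=V$. For $K\in\D(\A)$ put $K^\vee=\RHom_\A(K,\A)$. The functor
$F_K=K^\vee\otimes_\A-$ goes from $\D(\A)$ to $\D(U_\gamma)$, with left
adjoint $K\otimes_{U_\gamma}-$.

By localization \cite{BL}, $\D(U_\gamma)$ is the $G$-equivariant derived
category of twisted $D$-modules on $G/B\times G/B$. It is generated by the
$\Delta_w$, which are the invertible kernels of the intertwining functors.
The graded endomorphism ring of $U_\gamma$ is $H^*_G(G/B)=S$, with $\h$ in
degree $2$. That of $\Delta_w$ is also $S$, and the left and right actions
of $S$ on $\Delta_w$ differ by $w$.

The ring $S$ acts on the right of $\D(\A)$ as the cohomology operators of
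the Koszul algebra. There is a spectral sequence of $S$-modules from
$S\otimes\mathrm{Ext}^*_{\HC(\A)}(K,K')$ to $\Hom^*_{\D(\A)}(K,K')$. So the
latter is finitely generated over $S$, and
\begin{equation}
\chi(K,K')=\mathrm{rank}_S\Hom^{even}_{\D(\A)}(K,K')
-\mathrm{rank}_S\Hom^{odd}_{\D(\A)}(K,K').
\end{equation}

Each $K\in\D(\A)$ induces $K_*:\HH_*(U_\gamma)\to\HH_*(\A)$. This map
depends additively on $[K]\in V$ and is compatible with composition of
kernels \cite{Ke}.

\begin{Lem}
(i) Under the action of the $\Delta_w$, $\HH_{2i}(U_\gamma)\cong H^{N-i}$
as $W_\gamma$-modules.

(ii) If $V$ and $H^{N-i}$ have a common constituent, then $K_*$ is
non-zero on $\HH_{2i}(U_\gamma)$ for some $K\in\D(\A)$.
\end{Lem}

{\em Proof}. (i): $U_\gamma$ is Calabi--Yau of dimension $2N$, and
$\HH^*(U_\gamma)=H^*(G/B)=H$ by \cite{So3}. The kernel $\Delta_w$ acts on
this quotient of $S$ by $w$. Since $\HH_*$ is free of rank one over
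$\HH^*$, the assertion holds up to a character independent of $i$. We
check it on $\HH_0=\C\cdot1$. Let $d$ be the product of the positive
coroots. The Hattori--Stallings rank of the principal series bimodule with
parameters $(\gamma,\mu)$ is $d(\mu)/d(\gamma)$: it is polynomial in
$\mu$, and for dominant $\mu-\gamma$ this follows from Weyl's dimension
formula. For $\mu=w\gamma$ we get $\sgn(w)$, which is the character of
$H^N$.

(ii): By (1), there are $K$ and $K'$ such that $[F_{K'}K]\in\Z[W_\gamma]$
acts non-trivially on the common constituent. Its action on
$\HH_{2i}(U_\gamma)$ is $(K'^\vee)_*K_*$. \hfill Q.E.D.

\begin{Prop}
Assume that $\A$ is Calabi--Yau of dimension $2n$ with center $\C$, and
that $V$ and $H^{N-n}$ have a common constituent. Then
$V\cong\mathrm{Ind}_{W'}^{W_\gamma}\epsilon$ for a subgroup $W'$ and a
character $\epsilon:W'\to\{\pm1\}$.
\end{Prop}

{\em Proof}. (a) Let $K\in\D(\A)$ and $u\in\HH_{2n}(U_\gamma)$ satisfy
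$K_*u\ne0$. Such a pair exists by Lemma 3.3. We claim that the evaluation
$e:K\otimes K^\vee\to\A$ has an equivariant section.

The map $K_*$ is the composite (cf.\ \cite{BD}, \S4)
$$\HH_*(U_\gamma)\to\HH_*(U_\gamma,K^\vee\otimes K)
=\HH_*(\A,K\otimes K^\vee)\stackrel e\to\HH_*(\A).$$
We have $\HH_{2n}(\A,X)=\Hom_{\A^e}(\A,X)$. So $u$ gives a map
$\sigma:\A\to K\otimes K^\vee$ such that $e\sigma$ is a non-zero scalar.
The displayed maps are canonical, so they also exist for $G$-equivariant
Hochschild homology. The same holds for the Calabi--Yau isomorphism,
because it is an isomorphism of bimodules placed in a single degree and
$G$ is connected. The class $u$ lifts to an equivariant class because
$H^*_G(G/B)\to H^*(G/B)$ is onto. This proves the claim. Hence
{\em each $X\in\D(\A)$ is naturally a retract of $K\otimes F_KX$.}

(b) Invert all non-zero homogeneous elements of $S$ in $\D(\A)$, and let
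$\mathcal T(\A)$ be the idempotent completion of the result. It is a
$2$-periodic triangulated category, with finite dimensional morphism
spaces over the field $\mathbf k$ of fractions of degree zero.

For $w\ne w'$, the module $\Hom^*(\Delta_w,\Delta_{w'})$ is torsion, as
one sees by comparing the left and right actions of $S$. Hence
$\mathcal T(U_\gamma)$ is semisimple, with the $\Delta_w$ and their shifts
as simple objects. Let $\varphi$ be a morphism in $\mathcal T(\A)$. Choose
$\psi$ with $F_K(\varphi)\psi F_K(\varphi)=F_K(\varphi)$. By (a), the
morphism $\psi'=e\circ(K\otimes\psi)\circ\sigma$ satisfies
$\varphi\psi'\varphi=\varphi$, once $\sigma$ is scaled so that
$e\sigma=1$. So all endomorphism algebras in $\mathcal T(\A)$ are
semisimple, and $\mathcal T(\A)$ is semisimple.

(c) Choose one simple object $x$ from each pair $x\not\cong x[1]$. Then
$K_0(\mathcal T(\A))$ is the sum of $\bigoplus\Z x$ and a group killed by
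$2$. The $x$ are orthogonal for the Euler form, with norms
$\dim_{\mathbf k}\End(x)>0$. By (4), the map $V\to\bigoplus\Z x$ preserves
the Euler forms. Since $V$ is unimodular, it embeds as an orthogonal
direct summand. A basis vector $x$ is not the sum of two non-zero
orthogonal lattice vectors, so it lies in $V$ or in $V^\perp$. Therefore
$$V=\bigoplus_{x\in\Pi}\Z x$$
for some set $\Pi$ of simple objects. The equivalences $-\otimes\Delta_w$
act on this lattice by signed permutations.

(d) It remains to prove that $W_\gamma$ is transitive on $\Pi$. By
additivity, some $x\in\Pi$ induces a non-zero map on $\HH_{2n}$. The class
of $x\oplus x$ in $K_0(\mathcal T(\A))$ comes from $V$. By Thomason's
theorem on dense subcategories \cite{Th}, $x\oplus x$ is the image of an
object $K\in\D(\A)$. Its class in $V$ is $2x$, so (a) applies to this $K$.
For $y\in\Pi$ we thus have $F_Ky\ne0$. Hence
$$\Hom^*(K\otimes\Delta_w,y)=\Hom^*(\Delta_w,F_Ky)\ne0$$
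for some $w$, and $y$ is a shift of $x\otimes\Delta_w$. \hfill Q.E.D.

\section{Birationally rigid orbits}

In this section $\g$ is simple and $\0\ne\{0\}$ is birationally rigid.

\begin{Prop}
Assume that $Y$ has an NCCR. Then there is a Harish-Chandra algebra $\A$
with the following properties.

(i) $\A$ is Calabi--Yau of dimension $2n$, with center $\C$ and with
$\HH^2(\A)=0$.

(ii) Some finitely generated equivariant $\A$-module has Gelfand--Kirillov
dimension $2n$ and right infinitesimal character $\gamma(\0)$.
\end{Prop}

{\em Proof}. Take $\Lambda=\End_R(M)$ as in Lemma 2.2. Then $M$ is a
vector bundle on the smooth variety $Y^\circ$, and
$H^i(Y^\circ,\Lambda)=0$ for $i=1,2$. The Rees algebra of the quantization
$A_0$ of $R$ microlocalizes to a sheaf $A_\hbar$ on $Y^\circ$. The bundle
$M$ deforms to a locally free right $A_\hbar$-module $M_\hbar$. It does so
equivariantly for the reductive group $G\times\C^*$.

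Put $\mathcal E=\mathcal End(M_\hbar)$, and let $\A_\hbar$ be the algebra
of its $\C^*$-finite sections. Then $\A_\hbar/\hbar=\Lambda$. We define
$\A=\A_\hbar/(\hbar-1)$, so that $\gr\A=\Lambda$. For $\xi\in\g$, let
$\xi_M$ be the derivative of the $G$-action on $M_\hbar$. The operators
$m\mapsto\hbar\xi_M(m)+m\xi$ are $A_\hbar$-linear and define a quantum
moment map. Thus $\A$ is a Harish-Chandra algebra.

By the argument in the second half of Lemma 2.3, the sections of $M$ which
extend to $M_\hbar$ form a submodule of full rank. So the $\C^*$-finite
sections of $M_\hbar$, at $\hbar=1$, form an $(\A,A_0)$-bimodule as
required in (ii).

An NCCR of $R$ is a symmetric order, and is Calabi--Yau of dimension $2n$
(\cite{IR}; \cite{Gi}, \S7.2). In particular $\A$ is smooth. Central
elements of $\A$ are $G$-invariant, so their symbols lie in $R^G=\C$.
Hence the center is $\C$.

We next prove that $\HH^i(\A)=0$ for $i=1,2$. Let $P_\bullet$ be a finite
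graded projective bimodule resolution of $\A_\hbar$ over $\C[\hbar]$, and
put $\mathcal C=\Hom(P_\bullet,\mathcal E)$. The terms of this complex of
sheaves have no $H^1$ or $H^2$. So
$H^i(\Gamma(\mathcal C))=\mathbf H^i(Y^\circ,\mathcal C)$ for $i\le2$, and
it suffices to show that this group is $\hbar$-torsion for $i=1,2$.

By Morita invariance, the cohomology sheaves of $\mathcal C/\hbar$ are the
sheaves of polyvector fields. The Bockstein operator is the Poisson
differential, which the symplectic form identifies with the de Rham
differential \cite{Br}. Let $\mathcal C'\subset\mathcal C$ be the
d\'ecalage, with terms
$\{c\in\hbar^j\mathcal C^j;\ dc\in\hbar^{j+1}\mathcal C^{j+1}\}$. Then
$\mathcal C'/\hbar$ is quasi-isomorphic to the Bockstein complex
(\cite{BMS}, \S6), that is, to $\Omega^\bullet_{Y^\circ}$. By
Proposition 2.1, (iii) and $\hbar$-adic completeness,
$\mathbf H^i(\mathcal C')=0$ for $i=1,2$. Since a power of $\hbar$ kills
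$\mathcal C/\mathcal C'$, the assertion follows.

Finally, $\A^!=\omega[-2n]$ for an equivariant filtered bimodule $\omega$
with $\gr\omega\cong\Lambda$. Lift $1\in\Lambda$ to an invariant element
$v\in\omega$, and define $\nu$ by $va=\nu(a)v$. Then $\nu$ is a
$G$-equivariant automorphism with $\gr\nu=\mathrm{id}$, so $\log\nu$ is a
$G$-invariant derivation. As $\HH^1(\A)=0$, it equals $\mathrm{ad}(c)$ for
some $c$ in the finite dimensional algebra $\A^G$. Hence $\nu$ is
conjugation by $\exp(c)$, and $\omega\cong\A$. \hfill Q.E.D.

\begin{Thm}
If $\0$ is birationally rigid and $Y$ has an NCCR, then $\gamma(\0)$ is
regular.
\end{Thm}

{\em Proof}. Suppose that $\gamma(\0)$ is singular. Take it dominant, and
add an element of the root lattice to get a regular dominant $\gamma$.
Translating the module of Proposition 4.1, (ii) from $\gamma(\0)$ to
$\gamma$, we get $X\in\HC(\A)$ of dimension $2n$. If $s$ fixes
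$\gamma(\0)$, then $\theta_sX\ne0$.

By Proposition 3.1, $V$ has a constituent in common with $H^{N-n}$. On the
other hand, $\HH_{2i}(\A)=\HH^{2n-2i}(\A)$ vanishes for $i>n$ and for
$i=n-1$. So, by Lemma 3.3,
\begin{equation}
\Hom_{W_\gamma}(V,H^j)=0\quad\mbox{for $j<N-n$ and for $j=N-n+1$.}
\end{equation}
In particular $b(E)\ge N-n$ for each constituent $E$ of $V$.

This excludes exceptional constituents. Indeed, such a constituent would
force one of the following:

$\g=E_7$, $\gamma(\0)$ is integral, and $\dim\0\ge104$;

$\g=E_8$, $\gamma(\0)$ is integral, and $\dim\0\ge188$;

$\g=E_8$, $W_\gamma$ has a factor $E_7$, and $\dim\0\ge216$.

\noindent
The birationally rigid orbits in the first two ranges are $A_4+A_1$ in
$E_7$, and $A_4+A_1$, $2A_3$, $A_4+2A_1$, $A_4+A_3$, $A_5+A_1$,
$D_5(a_1)+A_2$ in $E_8$. All have dimension at most $202$, and none has
integral $\gamma(\0)$ by the tables of \cite{MM}.

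We can now apply Propositions 3.2 and 3.4. We have
$V=\mathrm{Ind}_{W'}^{W_\gamma}\epsilon$. Since $V$ contains $\sgn$, the
character $\epsilon$ is the restriction of $\sgn$. Since $V\otimes\sgn$
has a constituent in common with $\h$, the group $W'$ fixes some non-zero
$z\in\h$.

Recall that $S\cong H\otimes S^W$ and that $S^W$ has no elements of degree
one. By (5), $S$ contains no non-zero $W'$-anti-invariant of degree
$N-n+1$. But it contains a non-zero $W'$-anti-invariant $f$ of degree
$N-n$, and then $zf$ is one of degree $N-n+1$. This is a contradiction.
\hfill Q.E.D.

\section{Construction of noncommutative resolutions}

In this section $\0$ is arbitrary, and we assume that $\gamma(\0_L)$ is
regular for $L$. For a general rational $\lambda$, the quantization
$A=A_\lambda$ of Proposition 2.1 then has a regular rational infinitesimal
character $\gamma$.

\begin{Prop}
The algebra $A$ is smooth.
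\end{Prop}

{\em Proof}. The ring $\gr A=R$ is a self-dual Cohen--Macaulay module over
the Gorenstein rings $R\otimes R$ and $\gr U_\gamma$. Hence
$A^!=\omega[-2n]$, where $\omega$ is freely generated as a left $A$-module
by a $G$-invariant element $v$, and the double dual of $A$ over $A^e$ is
$A$. For the same reason, $A^*=\RHom_{U_\gamma}(A,U_\gamma)$ is a shift of
a free left $A$-module of rank one. By biduality, the natural map
$$\iota:\HH_{2n}(A,X)\to\Hom_{A^e}(\omega,X)$$
is bijective when $X$ is a perfect $A^e$-module. As $U_\gamma$ is smooth,
$A\otimes_{U_\gamma}A$ and $A^*\otimes_{U_\gamma}A$ are perfect.

Induction and restriction along $U_\gamma\to A$ preserve perfect
complexes. They give maps
$$\HH_*(U_\gamma)\to\HH_*(A,A\otimes_{U_\gamma}A)\to\HH_*(A)
\to\HH_*(A,A^*\otimes_{U_\gamma}A)\to\HH_*(U_\gamma),$$
whose composite is the action of $[A]\in\Z[W_\gamma]$. By Proposition 3.1
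and Lemma 3.3, (i), this composite is non-zero on some
$u\in\HH_{2n}(U_\gamma)$. Let $u'$ be the image of $u$ in $\HH_{2n}(A)$.
Its image in the next group is non-zero, and $\iota$ is injective on that
group. By naturality, $\iota(u'):\omega\to A$ is non-zero.

Since $u$ is $G$-invariant, $\iota(u')$ sends $v$ to a non-zero element of
$A^G=\C$. So it is an isomorphism. By construction it factors through
$A\otimes_{U_\gamma}A$. Thus $A$ is a direct summand of a perfect
bimodule. \hfill Q.E.D.

\begin{Thm}
If $\gamma(\0_L)$ is regular, then $Y$ has an NCCR.
\end{Thm}

{\em Proof}. Spread out $A$, a finite bimodule resolution of it, and
$X^\circ\to Y^\circ$. Reduce them to $k=\bar{\mathbf F}_p$ with $p\gg0$.
Then $\gr A_k=R_k$ is a normal Gorenstein domain, $A_k$ has finite global
dimension, and $\gamma$ becomes a regular $\mathbf F_p$-rational weight.

We first determine the center $Z_1$ of $A_k$. It contains the image $Z_0$
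of the $p$-center of $U_k$, over which $A_k$ is finite and
Cohen--Macaulay. Since $R_k^p$ is the Poisson center of $R_k$, we have
$$k[\bar\0]^p\subset\gr Z_0\subset\gr Z_1\subset R_k^p.$$
Comparing multiplicities, we see that $Z_0\subset Z_1$ is birational and
that $A_k$ has rank $p^{2n}$ over $Z_0$. In the same way, $U_k\to A_k$ is
surjective at the generic point. Because $\gamma$ is
$\mathbf F_p$-rational, $\Spec Z_0$ lies in the Frobenius twist of the
nilpotent cone. It is irreducible and $G$-stable, hence an orbit closure,
and the support of $\gr A_k$ shows that it is $\bar\0^{(1)}$. The algebra
$A_k$ is a maximal order (\cite{MR}, 5.1.6), so $Z_1$ is normal. Thus
$Z_1=R_k^{(1)}$, which we identify with $R_k$. The Azumaya locus of $A_k$
is $G$-stable, so it contains the open orbit.

Let $\Lambda$ be the completion of $A_k$ at the vertex, and let $Q$ be the
fraction field of $\hat R_k$. We claim that $\Lambda\otimes Q$ is a matrix
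algebra. By \cite{BM}, \S\S1.5--1.6, the completion of $U_{\gamma,k}$ at
the zero $p$-character is Morita equivalent to the completed
noncommutative Springer resolution. The latter comes from one finite
algebra defined over a localization of $\Z$. So it is generated over the
$p$-center by $m$ elements as a module, with $m$ independent of $p$. Hence
the central simple algebra $\Lambda\otimes Q$ is Morita equivalent to an
algebra of dimension at most $m$. Its index divides $p^n$, so the index is
$1$ when $p>m$.

Since $\Lambda$ is reflexive and Azumaya in codimension one, it follows
that $\Lambda=\End(M)$ with $M$ reflexive. Thus $\Lambda$ is an NCCR of
$\hat R_k$. The group $G(k)$ acts on $\Lambda$, so each $g^*M$ is a twist
of $M$ by a reflexive module of rank one. Such a module is invertible on
the orbifold. Therefore the non-free locus of $M$ in the orbifold is
$G$-stable. It has codimension at least $3$, so it is empty and $M$ is
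admissible.

Now apply Lemma 2.3 with $D$ the ring of Witt vectors of $k$. Localize the
resulting NCCR at the vertex of the generic fiber and complete it. We get
an NCCR of $\hat R_{k'}$, where $k'$ is the fraction field of $D$.
Lemma 2.2 finishes the proof. \hfill Q.E.D.

\section{Classification}

\begin{Lem}
A non-zero birationally rigid orbit $\0$ in a simple Lie algebra has
regular $\gamma(\0)$ if and only if it is in the list of the Introduction.
\end{Lem}

{\em Proof}. In type A there is no non-zero birationally rigid orbit. For
exceptional types the assertion is read from the tables of \cite{MM}.

In types B, C and D, the columns of the Young diagram of $\0$ have
distinct lengths $c_1>c_2>\cdots$ (\cite{Na2}). The formula of \cite{LMM},
Chapter 8, can be written as follows. The coordinates of $\gamma(\0)$ form
one string for each column. The string is
$$c_i/2-1,\ c_i/2-2,\ \ldots\quad(\mbox{non-negative terms})$$
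for odd $i$ in the orthogonal case and for even $i$ in the symplectic
case. For the other $i$ it is
$$c_i/2,\ c_i/2-1,\ \ldots\quad(\mbox{positive terms}).$$
Regularity means that the coordinates are distinct, and also non-zero in
types B and C.

In type C we have $c_1\equiv c_2\pmod2$. If both are even, then $0$
occurs. If both are odd, then $1/2$ occurs twice unless $c_2=1$. This
leaves $[2,1^{2a}]$.

In types B and D we have $c_2\equiv c_3\pmod2$. In type B, $c_1$ is odd.
Then $c_2$ must be even to avoid a repeated $1/2$, and $c_3=0$ to avoid a
zero. This leaves $[2^{2a},1^{2b+1}]$. In type D, $c_1$ is even. Then $c_2$
must be odd to avoid a repeated $1$, and $c_3=1$ to avoid a repeated
$1/2$. This leaves $[3,2^{2a},1^{2b+1}]$. In the three remaining families
the character is regular. \hfill Q.E.D.

\begin{Thm}
Let $\0$ be birationally induced from a birationally rigid orbit $\0_L$.
The following conditions are equivalent.

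(i) $Y$ has a noncommutative crepant resolution.

(ii) $\gamma(\0_L)$ is a regular infinitesimal character of $L$.

(iii) Each simple component of $\0_L$ is zero or is in the list of the
Introduction.
\end{Thm}

{\em Proof}. By Lemma 6.1 and Theorem 5.2, it remains to prove that (i)
implies (ii). By Lemma 2.2, $R$ has an NCCR given by an admissible module.
Apply Lemma 2.3 to the deformation of Proposition 2.1, (i), with
$D=\C[[t]]$. We get an NCCR of the completion of $\tilde R$ at the vertex.

Write $\0_L=\prod\0_i$ and $Y_L=\prod Y_i$ according to the simple
factors. Let $\Sigma_i\subset\Spec\tilde R$ be the closure of
$$\Bigl(G\times^L\bigl(\{0\}\times\prod_{j\ne i}Y_j\bigr)\Bigr)\times\C^*.$$
It is a cone, so it passes through the vertex. Localize our NCCR at a
generic point of the preimage of $\Sigma_i$, and complete it. The
transversal singularity along $\Sigma_i$ is $Y_i$. So we obtain an NCCR of
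the completion of $\C[\0_i]\otimes k$ at the vertex, for some field
$k\supset\C$. By Lemma 2.2, $Y_i$ has an NCCR. By Theorem 4.2,
$\gamma(\0_i)$ is regular if $\0_i\ne\{0\}$. For the zero orbit it is
$\rho$, which is also regular. \hfill Q.E.D.
\vspace{0.12cm}

For a partition $\mathbf d$, let $\mathbf d_{red}$ be the partition
obtained by erasing pairs of columns of equal length from its Young
diagram as long as possible.

\begin{Cor}
Let $\0$ be a nilpotent orbit of Jordan type $\mathbf d$.

(i) In a symplectic Lie algebra, $Y$ has an NCCR if and only if
$\mathbf d_{red}$ has the form $[1^{2b}]$ or $[2,1^{2a}]$.

(ii) In an orthogonal Lie algebra, $Y$ has an NCCR if and only if
$\mathbf d_{red}$ has the form $[1^b]$, $[2^{2a},1^2]$,
$[2^{2a},1^{2b+1}]$ or $[3,2^{2a},1^{2b+1}]$.

Here $a\ge1$ and $b\ge0$.
\end{Cor}

{\em Proof}. By \cite{Na2}, $\0$ is birationally induced from the product
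of the orbit of type $\mathbf d_{red}$ with zero orbits of general linear
factors. The orbit of type $\mathbf d_{red}$ is birationally rigid except
for the orthogonal type $[2^{2a},1^2]$. That orbit has the two Springer
resolutions of the Mukai flop of type D \cite{Na1}, so it is birationally
induced from a zero orbit. Now apply Theorem 6.2. \hfill Q.E.D.

\begin{Exam}
The closure of the minimal nilpotent orbit has a crepant resolution only
in type A. It has an NCCR exactly in types $A$, $B$, $C$, $F_4$ and $G_2$.
It has none in types $D_m$ $(m\ge4)$, $E_6$, $E_7$ and $E_8$.
\end{Exam}

\begin{Exam}
In $\mathfrak{sp}(6)$, the orbit $[4,1^2]$ is not Richardson. Its reduced
partition is $[2,1^2]$, so it has an NCCR. The orbit $[2^2,1^2]$ is
Richardson, with a Springer map of degree two. It is birationally rigid
with $\gamma(\0)=(2,1,0)$, so it has no NCCR.
\end{Exam}

\begin{Exam}
The seven listed orbits of $E_8$ have dimensions $112$, $128$, $162$,
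$168$, $188$, $200$ and $202$. These are the codimensions in $E_8$ of the
maximal rank subgroups of types $E_7+A_1$, $D_8$, $E_6+A_2$, $A_8$,
$D_5+A_3$, $2A_4$ and $A_5+A_2+A_1$. Thus these subgroups take the place
of the Levi subgroup in the formula $\dim\0=\dim G/L$ for a Springer
resolution.
\end{Exam}

\end{document}
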